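\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{informal}{Informal Theorem}
\newcommand{\eps}{\varepsilon}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}

\title{Rounding Almost Commuting Hamiltonians of Any Locality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Faisal, Natarajan and Poremba recently proved that a $2$-local qubit Hamiltonian whose terms commute up to $\eps$ can be made exactly commuting by moving each term by $O(\eps^{1/3})$. They asked whether the exponent can be raised to $1/2$, and whether rounding remains possible for higher locality, for qudits, and under bounds on average commutators.

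We show that rounding is possible for \emph{every} locality $k$ and \emph{every} local dimension, if the rounded terms may have exponentially decaying tails. On an arbitrary interaction hypergraph, each term moves by at most $\eps^{c}$ for small $\eps$, where $c>0$ depends only on $k$. If each term shares two or more qudits with boundedly many others, each term moves by $O(\sqrt\eps)$, which is optimal. Neither bound depends on the system size or on the degree of the hypergraph.

For bounded degree, we also obtain error bounds in terms of individual and average commutators, and we show that quasi-local rounding is within a constant factor of the best nonlocal rounding.
\end{abstract}

\section{Introduction}

Commuting local Hamiltonians are the basic solvable models of quantum many-body theory. Their terms can all be measured at once, and their time evolution factorizes. When they are $2$-local, their ground energy has a classical certificate~\cite{BV05}. Their most interesting features, however, need interactions among more than two particles. The toric code~\cite{Kit03}, for example, is $4$-local.

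\paragraph{Almost commuting Hamiltonians.}
A Hamiltonian $H=\sum_{i=1}^m h_i$ is \emph{$\eps$-almost commuting} if
\[
\|[h_i,h_j]\|\le\eps\qquad\text{for all }i,j.
\]
To \emph{round} it is to find exactly commuting terms $\hat h_i$ close to the $h_i$, with an error that vanishes with $\eps$ uniformly in $m$. For general Hermitian matrices, dimension-independent rounding is possible for pairs~\cite{Lin97} and impossible for triples~\cite{Dav85}. Faisal, Natarajan and Poremba~\cite{FNP26} showed that locality helps: they round $2$-local qubit Hamiltonians with error $O(\eps^{1/3})$ per term and prove a lower bound of $\Omega(\sqrt\eps)$.

\paragraph{Beyond two-body interactions.}
Their argument treats each qubit separately. This works because two distinct $2$-local terms meet in at most one qubit. For larger $k$, terms overlap in several sites, and repairing one commutator disturbs its neighbors. One must then show that these disturbances neither accumulate nor travel. This leads to the question we study:
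\begin{center}
\emph{Is every almost commuting $k$-local Hamiltonian close to a commuting one?}
\end{center}

\subsection{Our contributions}

The answer is yes for \emph{quasi-local} rounding. This means that $\hat h_i$ is approximated, with error exponentially small in $r$, by an operator on a neighborhood of radius $r$ of the support of $h_i$. These neighborhoods grow by only a bounded factor per step, even when the hypergraph has unbounded degree (Definition~\ref{def:rounding}). No ancillas are added, and the rounded terms commute exactly.

\begin{informal}[Formally, Theorem~\ref{thm:general}]
For every $k$ there is $c>0$ such that, for every $d$ and all $\eps\le\eps_0(k,d)$, each $\eps$-almost commuting $k$-local Hamiltonian on $d$-dimensional qudits, with terms of norm at most one, has a quasi-local rounding with $\|\hat h_i-h_i\|\le\eps^c$ for all $i$.
\end{informal}

Under a mild restriction on overlaps we match the lower bound of~\cite{FNP26}, which holds even against nonlocal roundings.

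\begin{informal}[Formally, Theorem~\ref{thm:sharp}]
If each term shares two or more qudits with at most $L$ other terms, there is a quasi-local rounding with $\|\hat h_i-h_i\|\le\mathrm{poly}(d^k,L+1)\sqrt\eps$ for all $i$.
\end{informal}

The restriction holds for all Hamiltonians of bounded degree, including all finite-range lattice models. It also holds for every $2$-local Hamiltonian with one term per support, whatever its degree. For such Hamiltonians on qubits, which is the setting of~\cite{FNP26}, the tails can be avoided (Remark~\ref{rem:qubits}).

\subsection{Applications}

\paragraph{Individual and average commutators.}
For bounded degree, the term $h_i$ moves by $O(\sqrt{\eps_i})$, where $\eps_i$ is its own largest commutator norm. Hence $\|\hat H-H\|=O(m\sqrt{\bar\eps})$, where $\bar\eps$ is the average commutator norm of overlapping terms. This gives, for bounded degree, the two kinds of bound asked for in~\cite[Section~1.5]{FNP26}.

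\paragraph{Comparison with nonlocal rounding.}
Again for bounded degree, every commuting approximation, however nonlocal, can be replaced by a quasi-local one whose error on each term is larger by at most a constant factor.

\subsection{Related work}

The closest work is~\cite{FNP26}, from which we take the decomposition of terms into local components and the operations of pinching and snapping. Earlier, Arad~\cite{Ara11} used compactness to round $2$-local projectors for fixed degree and dimension, without a rate.

The sequential procedure of Section~\ref{sec:reflections} is due to Chao, Reichardt, Sutherland and Vidick~\cite[Theorem~3.2]{CRSV17}. They round $m$ projectors with error $8m\eps$ when $\eps\le1/(32m)$. Their bound is vacuous for large systems and says nothing about locality. Our contribution there is an analysis that removes the dependence on $m$ and proves exponential decay of the tails.

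The idea that a qudit lying in many commuting terms is classical for most of them is in the spirit of Aharonov and Eldar~\cite{AE15}. Ranard, Walter and Witteveen~\cite{RWW26} round approximate quantum cellular automata in one dimension, a related problem that they solve by different methods. The scale $\sqrt\eps$ also appears as the Lieb--Robinson velocity of almost commuting Hamiltonians~\cite[Appendix~C]{HHKL18}. We know of no earlier rounding theorem for general $k$ that is uniform in the system size.

\subsection{Technical Overview}

\paragraph{Pinching as Gaussian elimination.}
Each term is a combination of reflections, one for each gap in its spectrum, so we first round reflections. We fix them one at a time and pinch all remaining ones by the one just fixed. Up to constants, fixing reflection $t$ changes the matrix of commutator norms by
\[
c_{ab}\ \longmapsto\ c_{ab}+c_{at}c_{tb}.
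\]
This is the update rule of Gaussian elimination, and as usual its iterates are bounded by sums over walks. For bounded degree these sums converge independently of $m$.

\paragraph{Why the tails decay.}
Small commutators between distant terms do not by themselves give locality. Moving one reflection can move its neighbor by a comparable amount, so an influence might travel undamped along the order of elimination. We compare two runs of the procedure and track the differences of their \emph{commutators} as well as of their operators. Two formulas for the update, one suited to nearby indices and one to distant indices, together give exponential decay.

\paragraph{High degree.}
If many terms meet in a set $C$ and are otherwise disjoint, most of them act on $C$ as almost classical controls. When $L$ is bounded, only single qudits can play the role of $C$. We make the controls exactly classical at cost $O(\sqrt\eps)$, after which each term commutes exactly with all but boundedly many others. In general the sets $C$ are larger and overlap one another. We then use the sunflower lemma to arrange the controls in $k$ levels, each of bounded degree relative to the lower ones, and we round one level at a time.

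\subsection{Discussion and Future Work}

We do not know whether the exponent $1/2$ holds on arbitrary hypergraphs. Our $c$ deteriorates with $k$, and we have not optimized it or the other constants. Apart from Remark~\ref{rem:qubits}, we do not address when tails can be removed. Finally, our results do not place the $k$-local problem in $\mathsf{NP}$. They relate it to a commuting problem with tails, whose complexity remains to be understood.

\section{Preliminaries}

All Hilbert spaces are finite-dimensional, and $\|\cdot\|$ is the operator norm. A \emph{contraction} has norm at most one, and a \emph{reflection} is a Hermitian unitary. In a $k$-local Hamiltonian, $h_i$ is Hermitian and is supported on a nonempty set $S_i$ of at most $k$ qudits of dimension $d\ge2$.

\begin{definition}[Quasi-local rounding]\label{def:rounding}
A \emph{neighborhood system of size $K$} assigns to each qudit $v$ a set $N(v)\ni v$ of at most $K$ qudits, each of which equals $v$ or shares a term with $v$. Write $N(T)=\bigcup_{v\in T}N(v)$, and let $N^r$ be the $r$-fold iterate.

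A \emph{$(\delta,\nu,K)$-rounding} of $H$ is a family of commuting Hermitian operators $\hat h_i$ with $\|\hat h_i-h_i\|\le\delta$ such that, for some neighborhood system of size $K$ and all $i$ and $r\ge0$, the operator $\hat h_i$ is within $\delta\nu^r$ of an operator supported on $N^r(S_i)$.
\end{definition}

Thus $|N^r(S_i)|\le kK^r$. On a finite-range lattice, $N^r(S_i)$ lies within distance $O(r)$ of $S_i$. Our theorems allow $\nu<1/K$, so the decay beats the growth of the neighborhoods.

\paragraph{Pinching and snapping.}
For a reflection $V$, put $\cP_V(X)=\frac12(X+VXV)$ and $F_X=X-\cP_V(X)=\frac12[X,V]V$. Separating the parts that commute and anticommute with $V$ gives, as in~\cite{CRSV17},
\begin{equation}\label{eq:pinch}
[\cP_V(X),\cP_V(Y)]=\cP_V([X,Y])-[F_X,F_Y].
\end{equation}
A projective measurement $\{\Pi_x\}$ on a set $C$ of qudits defines \emph{pinching} and \emph{snapping} maps
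\[
\cP(X)=\sum_x\Pi_xX\Pi_x,\qquad \cS(X)=\sum_x\Pi_x\otimes\frac{\Tr_C(\Pi_xX)}{\Tr\Pi_x}.
\]
Both are unital and completely positive, hence contractive. The range of $\cS$ is the algebra of operators $\sum_x\Pi_x\otimes Y_x$, and $\cS(ZX)=Z\cS(X)$ for $Z$ in this range.

\begin{fact}[Sign function]\label{fact:sign}
Let $A,B$ be Hermitian with no eigenvalues in $(-\gamma,\gamma)$. There are linear maps $\cL_A,\cL_B$ with $[X,\sgn A]=\cL_A([X,A])$ for all $X$, likewise for $B$, and
\[
\|\cL_A\|\le\frac1\gamma,\qquad\|\cL_A-\cL_B\|\le\frac{2\|A-B\|}{\gamma^2},\qquad\|\sgn A-\sgn B\|\le\frac{\|A-B\|}{\gamma}.
\]
\end{fact}
\begin{proof}
Let $R_A(y)=(A+iy)^{-1}$. Then $\sgn A=\frac1\pi\,\mathrm{p.v.}\!\int_{\mathbb R}R_A\,dy$, so we may take $\cL_A(X)=-\frac1\pi\int_{\mathbb R}R_AXR_A\,dy$. The bounds follow from $\|R_A\|\le(\gamma^2+y^2)^{-1/2}$ and $R_A-R_B=R_A(B-A)R_B$.
\end{proof}

\paragraph{Spectral reflections.}
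Let $h$ be Hermitian, and let the gaps between its consecutive distinct eigenvalues have lengths $g_a$ and midpoints $t_a$. With $U_a=\sgn(h-t_a)$ and $\mu=(\lambda_{\min}+\lambda_{\max})/2$,
\begin{equation}\label{eq:spectral}
h=\mu I+\tfrac12\sum_ag_aU_a,\qquad\|h\|=|\mu|+\tfrac12\sum_ag_a.
\end{equation}

\paragraph{Slices.}
Let $X$ be Hermitian and supported on $S$, with $|S|\le k$, and let $C\subseteq S$. Fix a Hermitian operator basis $\{\tau_\alpha\}$ on $S\setminus C$, orthonormal for the normalized trace $\tr$. Then $X=\sum_\alpha X_\alpha\otimes\tau_\alpha$. We call the Hermitian operators $X_\alpha=\tr_{S\setminus C}(X\tau_\alpha)$ the \emph{slices} of $X$ on $C$.

\begin{fact}\label{fact:slices}
We have $\max_\alpha\|X_\alpha\|\le\|X\|\le d^{3k/2}\max_\alpha\|X_\alpha\|$. If $Y$ acts trivially on $S\setminus C$, then $\|[X_\alpha,Y]\|\le\|[X,Y]\|$.
\end{fact}
\begin{proof}
The map $\tr_{S\setminus C}(\,\cdot\,\tau_\alpha)$ is contractive because $\tr|\tau_\alpha|\le1$, and it sends $[X,Y]$ to $[X_\alpha,Y]$. Also $\|X\|^2\le d^{|S|}\sum_\alpha\tr X_\alpha^2$, where the sum has at most $d^{2k}$ summands.
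\end{proof}

\paragraph{Spanners and sunflowers.}
A finite subset of a real vector space of dimension $p$ contains at most $p$ elements of which all its elements are combinations with coefficients in $[-1,1]$. To see this, choose a basis of its span from the subset with maximal absolute determinant, and apply Cramer's rule. We call these elements a \emph{spanner}, following~\cite{AK08}.

A \emph{sunflower} with core $C$ is a family of distinct sets containing $C$ whose \emph{petals} $S\setminus C$ are disjoint. By the Erd\H{o}s--Rado lemma~\cite{ER60}, any family of more than $(k+1)!\,p^k$ distinct sets of size at most $k$ contains a sunflower with $p$ members.

\section{Sequential Pinching of Many Reflections}\label{sec:reflections}

Let $\rho$ be a metric on $\{1,\dots,M\}$ with values in $\{0,1,2,\dots,\infty\}$. Assume it has \emph{growth} $D\ge2$, meaning that at most $D^\ell$ indices lie at distance $\ell$ from any given index, for each finite $\ell\ge1$. Fix $0\le u_1\le\dots\le u_M\le1$ and $0<\theta<1$. Reflections $U_1,\dots,U_M$ are \emph{admissible} if
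\[
\|[U_a,U_b]\|\le u_a\theta^{\rho(a,b)}\qquad\text{for all }b<a.
\]
Put $\lambda=4D\theta$. The procedure of~\cite{CRSV17} starts from $A_a^1=U_a$ and, for $t=1,\dots,M$, sets
\[
\hat U_t=\sgn A_t^t,\qquad A_a^{t+1}=\cP_{\hat U_t}(A_a^t)\quad(a>t).
\]
By induction, $A_a^t$ is a Hermitian contraction commuting with $\hat U_1,\dots,\hat U_{t-1}$. The outputs therefore commute, and they lie in the algebra generated by the inputs. We write
\[
F_a^t=A_a^t-A_a^{t+1},\qquad\Gamma_{ab}^t=[A_a^t,A_b^t].
\]

\subsection{Errors do not accumulate}

\begin{lemma}\label{lem:walks}
For admissible inputs with $\lambda\le1/2$, we have $\|A_a^t-U_a\|\le\lambda u_a$ for $t\le a$, and
\[
\|\Gamma_{ab}^t\|\le u_a\lambda^{\rho(a,b)}\quad(t\le b<a),\qquad\|F_a^t\|\le u_a\lambda^{\rho(a,t)}\quad(t<a).
\]
In particular, $A_t^t$ has no eigenvalues in $(-\frac12,\frac12)$, and $\|\hat U_a-U_a\|\le2\lambda u_a$.
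\end{lemma}
\begin{proof}
A \emph{walk} is a sequence $a_0,\dots,a_p$, with $p\ge1$, whose consecutive entries are distinct. Its length is $\sum_i\rho(a_{i-1},a_i)$ and its weight is $\prod_i2\|[U_{a_{i-1}},U_{a_i}]\|$. At most $(2D)^\ell$ walks of length $\ell$ start at $a$. Those whose first step goes to a smaller index have weight at most $u_a(2\theta)^\ell$. Hence, for $s\ge1$,
\begin{equation}\label{eq:walks}
\text{the walks from $a$ with $a_1<a$ and length at least $s$ have total weight at most }2u_a\lambda^s.
\end{equation}
For distinct $a,b\ge t$, let $W^t(a,b)$ be the total weight of the walks from $a$ to $b$ whose interior entries are all less than $t$. We claim that
\[
2\|\Gamma_{ab}^t\|\le W^t(a,b),\qquad2\|A_a^t-U_a\|\le\sum_{j<t}W^j(a,j).
\]
Both hold for $t=1$. Suppose they hold at time $t$. The second inequality and~\eqref{eq:walks} give $\|A_t^t-U_t\|\le\lambda u_t\le1/2$. Fact~\ref{fact:sign} with $\gamma=1/2$ then gives $\|F_a^t\|\le\|\Gamma_{at}^t\|$, which proves the second inequality at time $t+1$. By~\eqref{eq:pinch},
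\[
2\|\Gamma_{ab}^{t+1}\|\le W^t(a,b)+W^t(a,t)W^t(t,b)\le W^{t+1}(a,b),
\]
because the product counts the walks that visit $t$ exactly once. This proves the claim. The stated bounds follow from~\eqref{eq:walks} and, for $\hat U_a$, from Fact~\ref{fact:sign}.
\end{proof}

\subsection{Influence decays exponentially}

For $0<\nu<1$, define
\[
\sigma=\Big(\frac{\nu}{10D}\Big)^2,\qquad\theta_0(D,\nu)=\frac{\sigma^2}{128D}.
\]
In this subsection we assume $\theta\le\theta_0(D,\nu)$, so that $\lambda\le\sigma^2$. Consider two runs of the procedure on admissible inputs with the same $\rho$, $u$ and $\theta$. For a quantity $X$ in the first run and its counterpart $X'$ in the second, write $\partial X=\|X-X'\|$.

\begin{lemma}\label{lem:stability}
Let $\phi_a\ge0$ satisfy $\phi_a\ge\nu^{\rho(a,b)}\phi_b$ for all $a,b$, and put $\psi_{ab}=\max(\phi_a,\phi_b)$. Suppose that
\[
\partial U_a\le2\phi_a,\qquad\partial[U_a,U_b]\le\tfrac14u_a\sigma^{\rho(a,b)}\psi_{ab}\quad(b<a).
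\]
Then $\partial\hat U_a\le2\,\partial U_a+u_a\phi_a$ for all $a$.
\end{lemma}
\begin{proof}
Put $\omega=D\sigma/\nu$. Then $\omega\le1/200$ and $\omega^2\le\sigma$. For every $a$ and $\ell\ge1$,
\begin{equation}\label{eq:sum}
\sum_{t:\ \rho(a,t)\ge\ell}(\sigma/\nu)^{\rho(a,t)}\le2\omega^\ell.
\end{equation}
We prove by induction on time that
\begin{equation}\label{eq:induction}
\partial A_a^t\le3\phi_a\quad(t\le a),\qquad\partial\Gamma_{ab}^t\le u_a\sigma^{\rho(a,b)}\psi_{ab}\quad(t\le b<a).
\end{equation}
This holds for $t=1$. Assume it for all $t\le j$.

\paragraph{The operators.}
Let $t\le j$ and $t<a$. By Fact~\ref{fact:sign}, $\partial\hat U_t\le6\phi_t$ and $F_a^t=\frac12\cL_{A_t^t}(\Gamma_{at}^t)\hat U_t$. Varying $\Gamma_{at}^t$, $\cL_{A_t^t}$ and $\hat U_t$ in turn gives
\begin{equation}\label{eq:dF}
\partial F_a^t\le\partial\Gamma_{at}^t+(12+6)\phi_tu_a\lambda^{\rho(a,t)}\le2u_a\sigma^{\rho(a,t)}\psi_{at}\le2u_a\phi_a(\sigma/\nu)^{\rho(a,t)}.
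\end{equation}
Summing over $t$ with~\eqref{eq:sum} gives
\begin{equation}\label{eq:dA}
\partial A_a^{j+1}\le\partial U_a+\tfrac12u_a\phi_a\le3\phi_a.
\end{equation}

\paragraph{The commutators.}
Fix $j<b<a$, and put $s=\rho(a,b)$ and $\psi=\psi_{ab}$. We may assume $s<\infty$, since otherwise $\Gamma_{ab}^t=0$ in both runs. Call $t\le j$ \emph{near} if it is within distance $2s$ of $a$ or $b$, and \emph{far} otherwise. We bound the increase of $\partial\Gamma_{ab}^t$ in step $t$.

For near $t$, use $\Gamma_{ab}^{t+1}=\cP_{\hat U_t}(\Gamma_{ab}^t)-[F_a^t,F_b^t]$. By Lemma~\ref{lem:walks} and~\eqref{eq:dF}, the increase is at most
\[
6u_a\lambda^s\phi_t+4u_a\sigma^{\rho(a,t)}\psi_{at}\lambda^{\rho(b,t)}+4u_a\lambda^{\rho(a,t)}\sigma^{\rho(b,t)}\psi_{bt}.
\]
There are at most $4D^{2s}$ near indices, and each has $\phi_t\le\nu^{-2s}\psi$. So the first summands total at most
\[
24u_a\psi(\lambda D^2/\nu^2)^s\le24u_a\psi(\sigma/100)^s\le\tfrac14u_a\psi\sigma^s.
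\]
For the second summand, use $\rho(a,t)\ge s-\rho(b,t)$, $\psi_{at}\le\nu^{-\rho(b,t)}\psi$ and $\lambda\le\sigma^2$. They bound it by $4u_a\psi\sigma^s(\sigma/\nu)^{\rho(b,t)}$. The third summand is symmetric. By~\eqref{eq:sum}, these two contribute at most $16\omega u_a\psi\sigma^s\le\frac14u_a\psi\sigma^s$ in total.

For far $t$, use instead
\[
\Gamma_{ab}^{t+1}=\Gamma_{ab}^t-[F_a^t,A_b^t]-[A_a^{t+1},F_b^t].
\]
We have
\[
\partial[F_a^t,A_b^t]\le2\,\partial F_a^t+2u_a\lambda^{\rho(a,t)}\partial A_b^t\le5u_a\psi(\sigma/\nu)^{\rho(a,t)}.
\]
Since $u_b\le u_a$, the other commutator obeys the same bound with $\rho(b,t)$ in the exponent. By~\eqref{eq:sum}, the far steps contribute at most $20u_a\psi\omega^{2s+1}\le\frac14u_a\psi\sigma^s$.

Adding these three contributions to the initial value proves~\eqref{eq:induction} at time $j+1$. Finally, $\partial\hat U_a\le2\,\partial A_a^a$, so~\eqref{eq:dA} gives the lemma.
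\end{proof}

\begin{corollary}[Truncation]\label{cor:truncation}
Let $\hat U_a^{[r]}$ be the output at $a$ when all inputs at distance more than $r$ from $a$ are replaced by $I$. Then $\|\hat U_a-\hat U_a^{[r]}\|\le u_a\nu^{r+1}$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:stability} with $\phi_b=\nu^{\max(r+1-\rho(a,b),\,0)}$. This equals $1$ at each replaced input. A commutator changes only if it involves a replaced input, and then it changes to zero. The hypotheses therefore follow from admissibility and $\theta\le\sigma/4$.
\end{proof}

\begin{corollary}[Transfer]\label{cor:transfer}
Suppose all $u_b=1$, and let $r\ge1$. If a Hermitian contraction $X$ satisfies $\|[X,U_b]\|\le\nu^{2r}$ whenever $\rho(a,b)<r$, then $\|[X,\hat U_a]\|\le10\nu^r$.
\end{corollary}
\begin{proof}
The operator $Y=X/2+i\sqrt{I-X^2/4}$ is unitary, and $X=Y+Y^\dagger$. The power series of the square root gives $\|[Y,U_b]\|\le\|[X,U_b]\|$. Take $YU_bY^\dagger$ as the second input, so that the second output is $Y\hat U_bY^\dagger$. With $\phi_b=\nu^{\max(r-\rho(a,b),\,0)}$ we have $\partial U_b\le2\phi_b^2$. For distinct $b,b'$,
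\[
\partial[U_b,U_{b'}]\le\min\big(8\psi_{bb'}^2,\,2\theta^{\rho(b,b')}\big)\le4\psi_{bb'}\theta^{\rho(b,b')/2}\le\tfrac14\sigma^{\rho(b,b')}\psi_{bb'}.
\]
Lemma~\ref{lem:stability} gives $\|[Y,\hat U_a]\|\le5\nu^r$.
\end{proof}

\section{Rounding with the Optimal Exponent}

\subsection{Bounded degree}

The next theorem needs no tensor product structure. Its hypothesis is weaker than a commutator bound, which lets us apply it after perturbing the terms.

\begin{theorem}\label{thm:degree}
Let $h_1,\dots,h_m$ be Hermitian, each with at most $q\ge2$ distinct eigenvalues. Let $G$ be a graph on $\{1,\dots,m\}$ of degree at most $\Delta\ge1$ such that nonadjacent terms commute. Let $\delta_i\ge0$, and suppose that for each edge $ij$ there are Hermitian $x,y$ with
\[
\|x-h_i\|\le\delta_i,\qquad\|y-h_j\|\le\delta_j,\qquad\|[x,y]\|\le\delta_i\delta_j.
\]
For $0<\nu<1$, put $B=20q/\theta_0(q\Delta,\nu)=O(q^6\Delta^5\nu^{-4})$. Then there are commuting Hermitian $\hat h_i$ with $\|\hat h_i\|\le\|h_i\|$ and $\|\hat h_i-h_i\|\le B\delta_i$. For each $r\ge0$, $\hat h_i$ is within $B\delta_i\nu^r$ of the algebra generated by the terms within distance $r$ of $i$ in $G$.
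\end{theorem}
\begin{proof}
Put $D=q\Delta$ and $\theta=\theta_0(D,\nu)$, and decompose each term as in~\eqref{eq:spectral}. For a gap $a$ of $h_i$, let $s_a=\delta_i/g_a$ and $u_a=20s_a/\theta$. Discard the gaps with $u_a>1$. This changes $h_i$ by at most $10q\delta_i/\theta=B\delta_i/2$.

Let $a$ and $b$ be retained gaps of adjacent terms $h_i$ and $h_j$, and take $x,y$ from the hypothesis. Since $s_a\le1/4$, neither $h_i-t_a$ nor $x-t_a$ has an eigenvalue in $(-g_a/4,g_a/4)$. The same holds for $b$. By Fact~\ref{fact:sign}, the reflections $V_a=\sgn(x-t_a)$ and $V_b=\sgn(y-t_b)$ satisfy
\[
\|V_a-U_a\|\le4s_a,\qquad\|V_b-U_b\|\le4s_b,\qquad\|[V_a,V_b]\|\le16s_as_b.
\]
Hence
\[
\|[U_a,U_b]\|\le8s_a+8s_b+16s_as_b\le\theta\max(u_a,u_b).
\]
All other pairs of retained reflections commute. Join two retained gaps when their terms are adjacent, let $\rho$ be the resulting graph metric, and order the gaps by increasing $u_a$. Then $\rho$ has growth $D$ and the reflections are admissible. Define
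\begin{equation}\label{eq:output}
\hat h_i=\mu_iI+\tfrac12\sum_{a\text{ retained in }h_i}g_a\hat U_a.
\end{equation}
These operators commute, and $\|\hat h_i\|\le\|h_i\|$ by~\eqref{eq:spectral}. Since $\frac12\sum_ag_au_a\le B\delta_i/2$, Lemma~\ref{lem:walks} gives $\|\hat h_i-h_i\|\le B\delta_i$. Replacing each $\hat U_a$ by $\hat U_a^{[r]}$ gives the last claim, by Corollary~\ref{cor:truncation}.
\end{proof}

\subsection{Qudits of high degree}

\begin{lemma}\label{lem:site}
Let $\mathcal C\subseteq\mathcal B$ be sets of Hermitian $d\times d$ matrices, and suppose $\|[z,b]\|\le\kappa$ for all $z\in\mathcal C$ and $b\in\mathcal B$, where $\kappa>0$. There is a projective measurement whose pinching and snapping maps satisfy
\[
\|b-\cP(b)\|\le4d^{3/2}\sqrt\kappa\quad(b\in\mathcal B),\qquad\|z-\cS(z)\|\le4d^{3/2}\sqrt\kappa\quad(z\in\mathcal C).
\]
\end{lemma}
\begin{proof}
Put $\eta=\sqrt{8d\kappa}$ and start with the trivial measurement. Suppose that for some $z\in\mathcal C$ and some current projector $\Pi_x$, the compression of $z$ to the range of $\Pi_x$ has a gap of length at least $\eta$ between consecutive eigenvalues. Then split $\Pi_x$ at this gap, and repeat. There are fewer than $d$ splits.

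We maintain $\|[\cP(z),\cP(b)]\|\le2\kappa$ for all $z\in\mathcal C$ and $b\in\mathcal B$, where $\cP$ is the current pinching. Given this bound, Fact~\ref{fact:sign} applied within the block shows that a split moves each $\cP(b)$ by at most $2\kappa/\eta$. By~\eqref{eq:pinch}, each commutator norm then grows by at most $8\kappa^2/\eta^2=\kappa/d$, so the bound persists.

At the end, $\|b-\cP(b)\|\le2d\kappa/\eta$. Each block of each $z$ has spectral width at most $d\eta$, so $\|\cP(z)-\cS(z)\|\le d\eta$. These two bounds sum to at most $4d^{3/2}\sqrt\kappa$.
\end{proof}

\begin{theorem}[Optimal rounding]\label{thm:sharp}
Let $H$ be an $\eps$-almost commuting $k$-local Hamiltonian on $d$-dimensional qudits. Suppose each term shares two or more qudits with at most $L$ other terms. For every $0<\nu<1$, $H$ has a $(\delta,\nu,K)$-rounding with
\[
\delta=\mathrm{poly}(d^k,L+1,1/\nu)\,\sqrt\eps,\qquad K=kd^2(L+1),\qquad\|\hat h_i\|\le\|h_i\|.
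\]
\end{theorem}
\begin{proof}
Assume $\eps>0$. For a qudit $v$, let $\mathcal B_v$ be the set of slices on $\{v\}$ of the terms containing $v$. Choose a spanner of $\mathcal B_v$, and for each of its at most $d^2$ elements choose a term that supplies it. A term containing $v$ is \emph{exceptional at $v$} if it is one of these suppliers or shares two or more qudits with one. At most $d^2(L+1)$ terms are exceptional at $v$.

Let $\mathcal C_v$ be the set of slices of the other terms containing $v$. Each of these terms meets each supplier only in $v$. Two applications of Fact~\ref{fact:slices} show that each $z\in\mathcal C_v$ commutes with each spanner element up to $\eps$. Hence $\|[z,b]\|\le d^2\eps$ for all $b\in\mathcal B_v$. Lemma~\ref{lem:site} provides maps $\cP_v$ and $\cS_v$.

Define $h_i'$ by applying to $h_i$, at each $v\in S_i$, the map $\cP_v$ if $h_i$ is exceptional at $v$ and the map $\cS_v$ otherwise. Then $h_i'$ is supported on $S_i$, and $\|h_i'\|\le\|h_i\|$. By contractivity and Fact~\ref{fact:slices},
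\[
\|h_i'-h_i\|\le\delta':=4k\,d^{(3k+5)/2}\sqrt\eps.
\]
On qudit $v$, the range of $\cS_v$ commutes with itself and with the range of $\cP_v$. So $h_i'$ and $h_j'$ commute exactly unless both terms are exceptional at a common qudit. Such pairs form a graph $G$ of degree at most $K$.

Apply Theorem~\ref{thm:degree} to the $h_i'$ with $q=d^k$ and all $\delta_i=\delta'$. For an edge $ij$ take $x=h_i$ and $y=h_j$, which is allowed because $\eps\le\delta'^2$. The resulting error is at most $(B+1)\delta'$. Let $N(v)$ consist of $v$ and the supports of the terms exceptional at $v$. This is a neighborhood system of size $K$, and the terms within distance $r$ of $i$ in $G$ are supported in $N^r(S_i)$.
\end{proof}

\paragraph{Optimality.}
The terms $\sqrt{\eps/2}\,X_1X_2$ and $\sqrt{\eps/2}\,Z_1Z_3$ have commutator norm $\eps$. By~\cite[Appendix~A]{FNP26}, every commuting Hermitian pair differs from one of them by at least $\sqrt\eps/2$. The exponent therefore cannot be improved.

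\paragraph{Runtime.}
Fix $k,d,L,\nu$ and $r$, and count arithmetic operations and diagonalizations of bounded-size matrices. Spanners can be found by exhaustive search in polynomially many operations. Each $\hat U_a^{[r]}$ involves only boundedly many terms. So the radius-$r$ approximations to all the $\hat h_i$ are computed with polynomially many operations.

\begin{remark}\label{rem:qubits}\normalfont
For qubits with $k=2$ and $L=0$, tails are unnecessary. A refinement of this kind is anticipated in~\cite[Section~1.5]{FNP26}, and we record it only to complete the comparison.

View the traceless parts of the slices at $v$ as vectors in $\mathbb R^3$. Slices $a,b$ of different terms satisfy $|a\times b|\le\eps$. Let $a$ be a longest slice, say of $h_i$, and let $z$ be a longest slice of the other terms. If there is no such $z$, or if $|z|\le\sqrt\eps$, replace the slices of all other terms by their scalar parts. Otherwise pinch every term along $a$. A slice of another term then moves by at most $\eps/|a|\le\sqrt\eps$. A slice $a'$ of $h_i$ moves by at most $|a'|(\sin\angle(a',z)+\sin\angle(z,a))\le2\sqrt\eps$. Doing this at every qubit gives commuting terms on the original supports, with error $O(\sqrt\eps)$.
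\end{remark}

\section{Rounding on Arbitrary Hypergraphs}

\begin{theorem}[Rounding for every locality]\label{thm:general}
For every $k$ there is $c>0$, and for every $k,d$ there are $\eps_0>0$ and $K$, such that the following holds for $0<\eps\le\eps_0$. Every $\eps$-almost commuting $k$-local Hamiltonian on $d$-dimensional qudits with $\|h_i\|\le1$ has an $(\eps^c,\eps^c,K)$-rounding.
\end{theorem}

\paragraph{Conventions.}
In this section, \emph{bounded} means bounded in terms of $k$ and $d$. The letters $c>0$ and $R\ge1$ denote constants depending only on $k$. We decrease $c$ and increase $R$ a number of times that also depends only on $k$. A quantity is \emph{small} if it is at most $\eps^c$, and $X\approx Y$ means that $\|X-Y\|$ is small. By taking $\eps_0$ small and halving $c$, we absorb bounded factors into $\eps^c$, and $r$-th powers of bounded factors into $\eps^{cr}$. A \emph{bounded combination} has boundedly many summands and bounded coefficients. A \emph{cell} is a nonempty subset of some $S_i$.

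\subsection{Generators and controls}

\begin{lemma}\label{lem:generators}
Each cell $S$ can be given a set $\cG_S$ of boundedly many reflections supported on $S$, and certain pairs of cells $C\subsetneq S$ can be designated ``$S$ is controlled by $C$'', so that:
\begin{enumerate}
\item[(a)] any two elements of $\bigcup_S\cG_S$ have small commutator;
\item[(b)] each $h_i$ is $\approx$ a bounded real combination of $\cG_{S_i}$;
\item[(c)] if $S$ is controlled by $C$, then each slice on $C$ of each element of $\cG_S$ is $\approx$ a bounded combination of $\cG_C$;
\item[(d)] in any sunflower of cells with nonempty core $C$, all but boundedly many members are controlled by $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
We treat cells of size $s=k,k-1,\dots,1$ in turn. Let $\mathcal F$ consist of the terms and the elements of all $\cG_S$ with $|S|>s$, each labeled by its support $S_i$ or $S$. Inductively, the commutator norms in $\mathcal F$ are at most $\kappa=\eps^c$.

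Let $|C|=s$. A \emph{candidate} on $C$ is a slice on $C$ of a member of $\mathcal F$ whose support contains $C$. Its \emph{petal} is that support minus $C$. A candidate is \emph{popular} if, for every set $T$ of at most $k$ qudits, it is a combination with coefficients in $[-1,1]$ of at most $d^{2k}$ candidates on $C$ whose petals avoid $T$. A term with support $C$ is popular, since its petal is empty.

Let $z$ be popular on $C$, and let $f\in\mathcal F$. Expand $z$ with $T$ equal to the support of $f$. Fact~\ref{fact:slices} gives $\|[z,f]\|\le d^{2k}\kappa$. Now let $z'$ be popular on any cell of size $s$. Expanding $z'$ with $T=C$ gives $\|[z,z']\|\le d^{4k}\kappa$.

Choose a spanner of the popular candidates on $C$. Let $\cG_C$ consist of $I$ and the spectral reflections of the spanner elements at gaps of length at least $\kappa^{1/3}$. By Fact~\ref{fact:sign}, all commutators involving the new reflections have norm at most $4d^{4k}\kappa^{1/3}$. This continues the induction and proves (a). By~\eqref{eq:spectral}, every popular candidate is $\approx$ a bounded real combination of $\cG_C$. This proves (b).

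Say that $S\supsetneq C$ is \emph{controlled by $C$} if all slices on $C$ of elements of $\cG_S$ are popular. Then (c) holds. For (d), remove $C$ itself from the sunflower if it is a member. Choose a spanner of the slices on $C$ coming from the sets $\cG_S$ of the remaining members, and remove the at most $d^{2k}$ members that supply it. Do this $k+1$ times. A set $T$ of at most $k$ qudits avoids all petals in one of the $k+1$ removed groups. Hence every surviving member is controlled by $C$.
\end{proof}

A \emph{word} is a product of boundedly many elements of $\bigcup_S\cG_S$. The next lemma says that the generators have bounded degree, up to controls from smaller cells.

\begin{lemma}\label{lem:supports}
There are sets $Q_S\subseteq S$ such that each qudit lies in boundedly many $Q_S$, and each $U\in\cG_S$ satisfies
\begin{equation}\label{eq:representation}
U\approx\sum_lz_lo_l.
\end{equation}
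Here the sum has boundedly many summands, each $z_l$ is a word in generators of proper subcells of $S$, and each $o_l$ has bounded norm and is supported on $Q_S$.
\end{lemma}
\begin{proof}
Say that a cell $C\subsetneq S$ \emph{shields} $S$ if every cell $S'\subseteq S$ meeting both $C$ and $S\setminus C$ is controlled by $S'\cap C$. Let $Q_S$ be $S$ minus the union of its shielding cells.

\paragraph{Bounded degree.}
Consider a sunflower of $p\ge2$ cells $S$, all with $v\in Q_S$. Its core $C$ contains $v$, so $C$ shields none of them. Each member other than $C$ therefore contains a cell $S'$ that meets both $C$ and its own petal and is not controlled by $S'\cap C$. At least $(p-1)/2^k$ of these cells have the same intersection $C_0$ with $C$. They form a sunflower with core $C_0$, so $p$ is bounded by Lemma~\ref{lem:generators}(d). By the sunflower lemma, $v$ lies in boundedly many $Q_S$.

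\paragraph{The representation.}
Start with $U=I\cdot U$, which has the form~\eqref{eq:representation} with $S$ in place of $Q_S$. We show that any shielding cell $C$ can be removed from the supports of the $o_l$. At most $k$ removals then complete the proof.

The generators of all subcells of $C$ are boundedly many reflections with small commutators. By Lemma~\ref{lem:walks} with the discrete metric, they are $\approx$ commuting reflections on $C$. Let $\{\Pi_x\}$ be the joint spectral measurement of these reflections, with snapping map $\cS$. Each $\Pi_x$ is $\approx$ a bounded combination of words in generators of subcells of $C$.

Every generator of a cell $S'\subseteq S$ is $\approx$ an element of the range of $\cS$. This is immediate if $S'$ is contained in $C$ or disjoint from it. Otherwise it follows from shielding and Lemma~\ref{lem:generators}(c). The same is then true of $U$ and of each $z_l$. Therefore
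\[
U\approx\cS(U)\approx\sum_l\cS(z_lo_l)\approx\sum_lz_l\,\cS(o_l)=\sum_{l,x}z_l\,\Pi_x\,\frac{\Tr_C(\Pi_xo_l)}{\Tr\Pi_x}.
\]
The last factor has norm at most $\|o_l\|$ and is supported on the support of $o_l$ minus $C$. Replacing each $\Pi_x$ by words finishes the removal.
\end{proof}

\subsection{Rounding one level at a time}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Join two qudits if they lie in a common $Q_S$, and let $\dist$ be the distance in this bounded-degree graph. Let $N(v)$ consist of $v$ and all cells $S$ with $v\in Q_S$. This is a neighborhood system of bounded size, and
\begin{equation}\label{eq:containment}
\dist(Q_S,T)<r\quad\Longrightarrow\quad S\subseteq N^r(T).
\end{equation}
An operator $X$ is \emph{localized at $T$} if $\|[X,Y]\|\le\eps^{cr}$ for all $r\ge R$ and all contractions $Y$ supported outside $N^r(T)$.

For $s=0,\dots,k$, we construct commuting reflections $\hat U$ for all $U\in\cG_S$ with $|S|\le s$. Generators of different cells are treated as distinct. Let $\cZ$ be the algebra generated by the $\hat U$, and let $\cE$ be the composition of the maps $\cP_{\hat U}$. Then $\cE$ is a contractive projection onto the commutant of $\cZ$, and it commutes with left and right multiplication by elements of that commutant. We maintain three properties.
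\begin{enumerate}
\item[(H1)] If $U\in\cG_S$ and $|S|\le s$, then $\hat U\approx U$ and $\hat U$ is localized at $S$.
\item[(H2)] $\cE(U)\approx U$ for every generator $U$, of any cell.
\item[(H3)] Let $o,o'$ be contractions supported on sets $T,T'$ of at most $k$ qudits. Then $\cE(o)$ is localized at $T$, and $\|[\cE(o),\cE(o')]\|\le\eps^{cr}$ whenever $\dist(T,T')\ge r\ge R$.
\end{enumerate}
They hold for $s=0$, where $\cE$ is the identity. Assume them for some $s<k$.

\paragraph{The inputs.}
Let $|S|=s+1$ and $U\in\cG_S$. In~\eqref{eq:representation}, replace each letter of $z_l$ by its rounded version to obtain $\hat z_l\in\cZ$. By (H1) and (H2),
\[
\sum_l\hat z_l\,\cE(o_l)=\cE\Big(\sum_l\hat z_lo_l\Big)\approx\cE(U)\approx U.
\]
Let $V_U$ be the sign of the Hermitian part of the left side. It commutes with $\cZ$. By Fact~\ref{fact:sign}, (H1) and (H3), we have $V_U\approx U$, and $V_U$ is localized at $S$.

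If $Q_S$ is empty, then $V_U\in\cZ$, and we set $\hat U=V_U$. The remaining $V_U$ are the inputs for this level. Since $\hat z_l$ commutes with the range of $\cE$, (H3) and Fact~\ref{fact:sign} give
\begin{equation}\label{eq:inputdecay}
\|[V_U,\cE(o')]\|\le\eps^{cr}\qquad\text{if }\dist(Q_S,T')\ge r\ge R,
\end{equation}
with $o'$ and $T'$ as in (H3). Expanding a second input $V_{U'}$, with $U'\in\cG_{S'}$, gives the same bound for $[V_U,V_{U'}]$ when $\dist(Q_S,Q_{S'})\ge r\ge R$. All commutators between inputs are also small, by Lemma~\ref{lem:generators}(a).

For distinct inputs, put $\rho(U,U')=1+\dist(Q_S,Q_{S'})$. This is a metric because each $Q_S$ has diameter at most one, and it has bounded growth $D$. After decreasing $c$, the two commutator bounds combine to show that the inputs are admissible, in any order, with all $u_a=1$ and $\theta=\eps^c$. Let $\hat U$ be the outputs of the procedure. They commute with each other and with $\cZ$, and $\hat U\approx V_U\approx U$ by Lemma~\ref{lem:walks}.

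\paragraph{Locality of the outputs.}
We apply Corollary~\ref{cor:transfer} with $\nu$ a sufficiently small positive power of $\eps$, splitting test operators into Hermitian and anti-Hermitian parts. Let $Y$ be supported outside $N^{2r}(S)$. If $\rho(U,U')<r$, then $N^r(S')\subseteq N^{2r}(S)$ by~\eqref{eq:containment}, so $\|[Y,V_{U'}]\|\le\eps^{cr}$ for $r\ge R$. The corollary shows that $\hat U$ is localized at $S$. This proves (H1) for $s+1$.

Similarly, if $\dist(Q_S,T')\ge2r$ and $\rho(U,U')<r$, then $\dist(Q_{S'},T')\ge r$. The corollary and~\eqref{eq:inputdecay} give, with new $c$ and $R$,
\begin{equation}\label{eq:outputdecay}
\|[\hat U,\cE(o')]\|\le\eps^{cr}\qquad\text{if }\dist(Q_S,T')\ge r\ge R.
\end{equation}

\paragraph{The new pinching.}
The new map $\cE^+$ is $\cE$ followed by the commuting pinchings by the new outputs. Let $o$ be a contraction supported on $T$, with $|T|\le k$, and let $r\ge R$. Call an output \emph{near} if $\dist(Q_S,T)<r$. The number of near outputs is at most the $r$-th power of a bounded constant. Summing~\eqref{eq:outputdecay} over distances at least $r$ shows that omitting the other pinchings changes $\cE^+(o)$ by at most $\eps^{cr}$.

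Take $o$ to be a generator and $r=R$. There are boundedly many near outputs. Each has small commutator with $\cE(o)\approx o$, by Lemma~\ref{lem:generators}(a). Thus $\cE^+(o)\approx o$, which is (H2).

For (H3), note that $\|[\cP_V(X),Y]\|\le\|[X,Y]\|+\|[V,Y]\|$ when $X$ is a contraction. Hence every contraction $Y$ satisfies
\[
\|[\cE^+(o),Y]\|\le\eps^{cr}+\|[\cE(o),Y]\|+\sum_{\hat U\text{ near}}\|[\hat U,Y]\|.
\]
If $Y$ is supported outside $N^{2r}(T)$, each summand is at most $\eps^{cr}$, by (H1), (H3) and~\eqref{eq:containment}. So $\cE^+(o)$ is localized at $T$.

Finally, suppose $\dist(T,T')\ge2r$, and take $Y=\cE(o')$. Every near output has $\dist(Q_S,T')\ge r$. So each summand is again at most $\eps^{cr}$, now by (H3) and~\eqref{eq:outputdecay}. Since
\[
[\cE^+(o),\cE^+(o')]=\cE^+\big([\cE^+(o),\cE(o')]\big),
\]
property (H3) holds for $\cE^+$. This completes the induction.

\paragraph{The rounded terms.}
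Obtain $\hat h_i$ from Lemma~\ref{lem:generators}(b) by replacing each $U$ with $\hat U$. These operators are Hermitian and commute. Moreover, $\hat h_i\approx h_i$, and $\hat h_i$ is localized at $S_i$. For $r\ge R$, average $\hat h_i$ over conjugation by all unitaries supported outside $N^r(S_i)$. The result is supported on $N^r(S_i)$ and lies within $\eps^{cr}$ of $\hat h_i$. For $r<R$, use $h_i$ itself. After a last decrease of $c$, all these errors are at most $\eps^{c(r+1)}$.
\end{proof}

\section{Applications to Almost Commuting $k$-Local Hamiltonians}

For any rounding with error $\delta$, we have $\|\hat H-H\|\le m\delta$. The ground energies of $H$ and $\hat H$ therefore differ by at most $m\delta$, and so do their free energies at every temperature.

For the next two corollaries, suppose each term overlaps at most $\Delta$ others. Let $G$ be the overlap graph, and let $B$ be the constant of Theorem~\ref{thm:degree} with $q=d^k$. Both roundings below have the tails given by that theorem.

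\subsection{Individual and average commutators}

\begin{corollary}
Let $\eps_i=\max_j\|[h_i,h_j]\|$, and let $\bar\eps$ be the mean commutator norm over the edges of $G$. There are commuting quasi-local terms with
\[
\|\hat h_i-h_i\|\le B\sqrt{\eps_i},\qquad\|\hat H-H\|\le Bm\sqrt{\Delta\bar\eps}.
\]
\end{corollary}
\begin{proof}
Since $\|[h_i,h_j]\|\le\sqrt{\eps_i\eps_j}$, Theorem~\ref{thm:degree} applies with $\delta_i=\sqrt{\eps_i}$, $x=h_i$ and $y=h_j$. The second bound follows from $\sum_i\eps_i\le m\Delta\bar\eps$ and the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Comparison with nonlocal rounding}

\begin{corollary}
Let $f_1,\dots,f_m$ be any commuting Hermitian operators on the qudits. There are commuting quasi-local terms with $\|\hat h_i-h_i\|\le B\|f_i-h_i\|$ for every $i$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:degree} with $\delta_i=\|f_i-h_i\|$, $x=f_i$ and $y=f_j$.
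\end{proof}

\end{document}
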